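\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ub}{\bar u}
\newcommand{\su}{\mathsf u}
\newcommand{\sw}{\mathsf w}
\newcommand{\bb}{\mathsf b}
\newcommand{\sa}{\mathsf a}
\newcommand{\sk}{\mathsf k}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\jb}[1]{\langle#1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title{Stability and optimal decay rates of contact waves of arbitrary strength: real gases, vortex sheets and Alfv\'en discontinuities}
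\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study viscous contact waves of arbitrary strength for one-dimensional hyperbolic-parabolic conservation laws, without the structural conditions of Liu and Xin. We prove that nonlinear asymptotic stability follows from two linear conditions. One concerns the scattering of waves by the frozen layer, and the other a parabolic flow on the contact manifold. We verify both conditions for all entropy waves of a general gas, and for heat-conducting vortex sheets at every Mach number when the Prandtl number is one or the Chapman--Rubesin law holds. In magnetohydrodynamics the parabolic flow is the curve shortening flow. As a consequence, Alfv\'en discontinuities with any rotation angle less than $\pi$ have stable viscous layers, provided the slow speed is at least one tenth of the Alfv\'en speed. At the angle $\pi$ there is no such layer. The layers radiate waves of unbounded mass, and we find the resulting decay rates in $L^\infty$ with their constants. The rate is exactly $t^{-1/3}$ for a radiating layer in a gas and exactly $t^{-1/4}$ for an Alfv\'en layer, in contrast with the rate $t^{-1/2}$ for the polytropic entropy wave.
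\end{abstract}

\section{Introduction}
We consider the system of viscous conservation laws
\begin{equation}\label{sys}
u_t+f(u)_x=(B(u)u_x)_x,\qquad x\in\R .
\end{equation}
The main example is planar magnetohydrodynamics (MHD) in Lagrangian coordinates,
\begin{equation}\label{mhd}
\begin{cases}
v_t-\su_x=0,\qquad \su_t+(p+\frac12|\bb|^2)_x=(\mu_1\su_x/v)_x,\\
\sw_t-\bb_0\bb_x=(\mu_2\sw_x/v)_x,\qquad (v\bb)_t-\bb_0\sw_x=(\mu_3\bb_x/v)_x,\\
E_t+\big((p+\frac12|\bb|^2)\su-\bb_0\sw\cdot\bb\big)_x
=\big((\kappa\theta_x+\mu_1\su\su_x+\mu_2\sw\cdot\sw_x+\mu_3\bb\cdot\bb_x)/v\big)_x .
\end{cases}
\end{equation}
Here $v$ is the specific volume, $\theta$ the temperature and $\su$ the normal velocity. The vectors $\sw,\bb\in\R^2$ are the tangential velocity and magnetic field, the constant $\bb_0$ is the normal field, and $E=e+\frac12(\su^2+|\sw|^2+v|\bb|^2)$. The coefficients $\mu_i,\kappa$ are smooth positive functions of $(v,\theta)$. The pressure $p$, internal energy $e$ and entropy $S$ are smooth functions of $(v,\theta)$ with
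\begin{equation}\label{eos}
\theta\,dS=de+p\,dv,\qquad p_v<0,\qquad e_\theta>0,\qquad \p_v^2p|_S>0 .
\end{equation}
Setting $\bb_0=0$ and deleting $\bb$ gives the Navier--Stokes system. The contact discontinuities of the corresponding inviscid systems include entropy waves, vortex sheets, and Alfv\'en discontinuities, across which $\bb$ rotates.

Dissipation spreads a contact discontinuity into a layer of width $\sqrt t$, the viscous contact wave. For artificial viscosity, its stability was studied by Xin \cite{X} and by Liu and Xin \cite{LX}, who assumed that the left and right eigenvectors of the contact field are constant along the contact curve. Xin and Zeng \cite{XZ} removed the condition on the left eigenvector. For the Navier--Stokes equations of a polytropic gas, stability of weak entropy waves was proved in \cite{HMX,HXY,HLM}. The decay rate $t^{-1/2}$ conjectured in \cite{HMX} was obtained by Liu, Wang and Xu \cite{LWX}. For large perturbations of weak waves we refer to \cite{HW} and, with the optimal rate, to \cite{LL}; for three dimensions, see \cite{HLWX}. Strong waves were considered in \cite{Z} for the polytropic entropy wave and in \cite{HXXY} for isentropic vortex sheets. The fate of Alfv\'en discontinuities under dissipation has long been discussed in plasma physics on the basis of computations and model equations, see \cite{W,WK}.

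In the stability theorems above the contact curve is a straight line in suitable conserved variables. This fails for a gas whose specific heat depends on the temperature, for a vortex sheet with viscous heating, and for an Alfv\'en discontinuity. The layer then acts as a piston with displacement of order $\sqrt t$, an effect known formally from the compressible Rayleigh problem \cite{Ho,VD}.

In this paper we treat such contact waves with no restriction on their strength. There are two difficulties. First, the radiated waves have unbounded mass and unbounded $L^2$ norm, and they steepen into shocks. Second, a strong layer couples the characteristic families at order one. It does so on two time scales: waves cross the layer in time $\sqrt t$, while the layer itself relaxes in time $t$. We separate the two scales by compactness arguments, each of which ends in a Liouville property for a linear problem. These are conditions (F) and (S) below. Like \cite{Go,HMX,LWX}, we use anti-derivatives, a diagonalized system and weights that are monotone across each wave, but we close pointwise bounds instead of $L^2$ bounds.

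We now introduce the viscous contact wave. We assume the following in an open set that contains all the states considered.
\begin{itemize}
\item[(H1)] $f'(u)$ is diagonalizable, with real eigenvalues $\lambda_k$ that increase strictly with $k$, where $k$ runs through consecutive integers including $0$. The right and left eigenvectors $r_k,l_k$ are smooth, with $l_jr_k=\delta_{jk}$. For $k\ne0$, $\lambda_k$ is simple, and $\gamma_k:=\nabla\lambda_k\cdot r_k$ is identically $1$ (genuinely nonlinear, GN) or $0$ (linearly degenerate, LD). The field $k=0$ is LD: its eigenspaces are tangent to a foliation on whose leaves $\lambda_0$ is constant, and we put $\gamma_0=0$. We write $\nu_k=l_kBr_k$. If $\lambda_0$ is multiple, then $r_0,l_0$ are matrices and we require $\nu_0$ to be diagonal.
\item[(H2)] In some coordinates $V=(V^I,V^{II})$, the system has the normal form of \cite{KS},
\[
A^0(V)V_t+A^1(V)V_x=\big(0,\ B^{II}(V)V^{II}_{xx}+Q(V)[V_x,V_x]\big).
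\]
Here $A^0,A^1$ are symmetric, $A^0$ is block diagonal, $A^0$ and $B^{II}$ are positive definite, and $Q$ is bilinear. The block $V^I$ may be absent.
\item[(H3)] No eigenvector of $f'(u)$ lies in $\ker B(u)$.
\end{itemize}
These hypotheses imply $\nu_k>0$. Let $u_\pm$ lie on one leaf $\cM$. By passing to a moving frame and subtracting a constant, we may assume that $\lambda_0=0$ and $f=0$ on $\cM$. Put $\xi=x/\sqrt t$. A \emph{viscous contact wave} is a map $U:\R\to\cM$, all of whose derivatives are $O(e^{-c\xi^2})$, together with a flux $J(\xi)$, such that
\begin{equation}\label{prof}
J'=\tfrac\xi2U',\quad l_0(U)\big(J+B(U)U'\big)=0,\quad U(\pm\infty)=u_\pm,\quad
J(\pm\infty)=\sum_{\pm k>0}m_kr_k(u_\pm).
\end{equation}
The last condition says that no wave comes in from infinity. We call the numbers $m_k$ the \emph{radiation coefficients}. Set
\[
U_1=\sum_{k\neq0}\lambda_k^{-1}r_kl_k\,(J+BU'),\qquad\text{so that}\qquad f'(U)U_1=J+B(U)U'.
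\]
Then $U+t^{-1/2}U_1$ solves \eqref{sys} up to $O(t^{-3/2})$.

For $j\ne0$, the \emph{upstream} side of the family $j$ is $\{jx<0\}$. Regard $U(\xi)$ as a steady solution of the inviscid system and linearize about it. The components $w_j$, $j\ne0$, of the perturbation satisfy the closed system
\begin{equation}\label{fast}
w_{j,t}+\lambda_j(U)w_{j,\xi}=\sum_{k\ne0}C_{jk}(\xi)w_k,\qquad C_{jk}=-l_j(U)\big((\lambda_kr_k)(U)\big)'.
\end{equation}
\begin{itemize}
\item[(F)] Every bounded solution of \eqref{fast} on $\R\times(-\infty,0)$, such that each $w_j$ tends to zero at upstream infinity uniformly in $t$, vanishes.
\end{itemize}
Applied to the steady solution $w_j=l_j\Phi/\lambda_j$, (F) gives the following fact.
\begin{itemize}
\item[(L)] If $\Phi(\xi)$ is bounded, $l_0\Phi=0$, and for $j\neq0$ we have $l_j\Phi'=0$ and $l_j\Phi\to0$ upstream, then $\Phi=0$.
\end{itemize}
Next, $X=\sqrt t\,(\xi U-2J)$ satisfies $X_x=U$ and $X_t=-J/\sqrt t$. It therefore solves the reduced problem
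\begin{equation}\label{red}
X_x\in\cM,\qquad l_0(X_x)\big(X_t-B(X_x)X_{xx}\big)=0 .
\end{equation}
For $r$ tangent to $\cM$, differentiating the eigenvector relations gives $-(r\cdot\nabla l_0)f'U_1=l_0f''(r,U_1)=(\nabla\lambda_0\cdot U_1)l_0r$. Hence the linearization of \eqref{red}, with coefficients evaluated at $U(x/\sqrt t)$, is
\begin{equation}\label{slow}
l_j\Phi_x=0\ \ (j\ne0),\qquad
l_0\Big(\Phi_t+\frac{\nabla\lambda_0\cdot U_1}{\sqrt t}\Phi_x-B\Phi_{xx}-(\Phi_x\cdot\nabla B)U_x\Big)=0 .
\end{equation}
\begin{itemize}
\item[(S)] Let $\Phi$ be a distributional solution of \eqref{slow} on $\R\times(0,1]$, with $\Phi,\Phi_x$ continuous. If $l_j\Phi\to0$ upstream for $j\ne0$, and $|\Phi|+\sqrt t|\Phi_x|\le Ct^\beta$ for some $\beta>0$, then $\Phi=0$.
\end{itemize}

In Section 2 we construct the ansatz and state the results. In Section 3 we prove that (F) and (S) imply nonlinear stability. In Section 4 we construct the layers for \eqref{mhd} and verify the two conditions.

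\textbf{Notations.} We write $\jb{x}=(1+x^2)^{1/2}$ and $\tau=(t^2+x^2)^{1/2}$. For a family $k\ne0$, the symbol $\pm$ is the sign of $k$. We fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The letters $C,c$ denote positive constants independent of $x$, $t$ and the initial time.

\section{Ansatz and the main results}
Let $u+R_k(s;u)$ be the integral curve of $r_k$ through $u$ (the leaf, if $k=0$), parametrized by $l_k(u)R_k(s;u)=s$. Put $c_0=0$, and $c_k=\lambda_k(u_\pm)$ for $k\neq0$. In the linear approximation, the flux $m_kt^{-1/2}$ leaving the layer produces a wave whose anti-derivative, as a function of $y=x-c_kt$, is
\[
\psi_k^{\rm in}(y)=-2m_k(-y/c_k)_+^{1/2}.
\]
If $k\ne0$ is LD, we put $\psi_k=\psi_k^{\rm in}$ and $L_k=(2\nu_k(u_\pm)t)^{1/2}$. If $k$ is GN, we put $L_k=t^{7/12}$ and
\[
\psi_k(y,t)=\min_{y'}\Big\{\psi_k^{\rm in}(y')+\frac{(y-y')^2}{2t}\Big\}.
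\]
This minimum is explicit. Reflect $y$ if $c_k<0$, and suppose that $M=m_k|c_k|^{-1/2}\ne0$. Then $\psi_{k,y}=Ms^{-1/2}$ at $y=-s+Mts^{-1/2}$ for $s>s_*$, and there is a single shock, at the point $y_k^*(t)$ where $s=s_*$. Equating the two competing minima gives
\begin{equation}\label{HL}
\begin{aligned}
&M>0:&& s_*=(Mt/4)^{2/3},&&\psi_{k,y}=0\ \text{ for }y>y_k^*;\\
&M<0:&& s_*=(2|M|t)^{2/3},&&\psi_{k,y}=\min(y,0)/t\ \text{ for }y>y_k^* .
\end{aligned}
\end{equation}
In all other cases we set $y_k^*=0$.

Let $\phi_k(\cdot,t)$ be the convolution of $\psi_k(\cdot,t)$ with the centered Gaussian of standard deviation $L_k$, and let $a_k=\phi_{k,y}$. Each wave rides on the tails of the faster ones, so these functions are always evaluated at
\[
y=x-c_kt-e_k\sqrt t,\qquad
e_k=2\sum_{j:\,c_j/c_k>1}\frac{m_j}{c_j}\Big(1-\frac{c_k}{c_j}\Big)^{-1/2}(\nabla\lambda_k\cdot r_j)(u_\pm).
\]
For large $t$, the ansatz is
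\begin{equation}\label{ansatz}
\begin{gathered}
u^\pm=u_\pm+\sum_{\pm k>0}R_k(a_k;u_\pm),\qquad \ub=U(\xi)+t^{-1/2}U_1(\xi)+\tilde u,\\
\tilde u=\sum_\pm\chi(\pm\xi)\big(u^\pm-u_\pm-t^{-1/2}U_1(\pm\infty)\big).
\end{gathered}
\end{equation}
Fix $\alpha>0$ small compared with the gaps between the eigenvalues along $U$. Define the disjoint cones $\Gamma_k=\{|x-c_kt|\le\alpha t\}$ and the smaller cones $\Gamma_k'=\{|x-c_kt|\le\alpha t/4\}$. Finally, let $\Lambda=\max_y(2\pi)^{-1/2}\int_0^\infty s^{-1/2}e^{-(s-y)^2/2}ds$ and
\[
A_k=|r_k(u_\pm)|\times
\begin{cases}
\Lambda|m_k||c_k|^{-1/2}(2\nu_k(u_\pm))^{-1/4},&k\text{ LD},\\
(4m_k^2/|c_k|)^{1/3},&k\text{ GN},\ m_k\ge0,\\
\frac32(4m_k^2/|c_k|)^{1/3},&k\text{ GN},\ m_k<0 .
\end{cases}
\]

\begin{Thm}\label{main}
Assume (H1)--(H3), and let $U$ be a viscous contact wave of any strength that satisfies (F) and (S). For every $\beta\in(0,\frac1{400}]$ there are $N$ and $T_0$ with the following property. If $T\ge T_0$ and
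\begin{equation}\label{data}
\big\|\jb{x}^N\big(u_0-\ub(\cdot,T)\big)\big\|_{H^N}\le T^{-N},
\end{equation}
then \eqref{sys} has a unique solution with $u(\cdot,T)=u_0$ and $u-\ub\in C([T,\infty);H^N)$. For $k\ne0$,
\begin{equation}\label{rate}
\sup_{|x-c_kt|\le\alpha t}\big|u(x,t)-U(x/\sqrt t)\big|=
\begin{cases}
A_kt^{-1/4}+O(t^{\beta-1/2}),&k\text{ LD},\\
A_kt^{-1/3}+O(t^{-3/8}),&k\text{ GN}.
\end{cases}
\end{equation}
Outside the cones $\Gamma_k$ with $k\neq0$ and $m_k\ne0$, in particular in the layer, $|u-U(x/\sqrt t)|\le Ct^{\beta-1/2}$.
\end{Thm}

For the Navier--Stokes system, let $u_\pm$ be any two states with the same pressure and normal velocity. We parametrize their isobar by the enthalpy $h=e+pv$, and assume that it extends, with \eqref{eos}, to all $h\ge\min h_\pm$. On it, $v$ and the diffusivities
\[
\sa=\mu_2/v,\qquad \sk=\kappa/(vc_p),\qquad\text{where }c_p=\p_\theta h|_p,
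\]
are functions of $h$.

\begin{Thm}\label{gas}
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\sw_+=\sw_-$ (entropy waves, with arbitrary transport laws);
\item[(b)] $\sa=\sk$ (Prandtl number one, with an arbitrary viscosity law);
\item[(c)] $\sa$ and $\sk$ are constant (the Chapman--Rubesin law, with an arbitrary Prandtl number).
\end{itemize}
Then, whatever the size of the jump, there is a viscous contact wave from $u_-$ to $u_+$ to which Theorem \ref{main} applies. Put
\begin{equation}\label{Delta}
\Delta=\int_\R\big(\sa\,v_h|\sw'|^2-\sk\,v_{hh}\,h'^2\big)\,d\xi .
\end{equation}
If $\Delta\ne0$, then $t^{1/3}\|u-U(\cdot/\sqrt t)\|_{L^\infty}$ tends to a positive limit. If $\Delta=0$, this norm is $O(t^{\beta-1/2})$.
\end{Thm}

For \eqref{mhd} with $\bb_0\ne0$ and $\bb\ne0$, let $c_s<c_A<c_f$ be the slow, Alfv\'en and fast speeds. They are the same on both sides of an Alfv\'en discontinuity.

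\begin{Thm}\label{alf}
Let $u_\pm$ form an Alfv\'en discontinuity, and let $\vartheta\in(0,\pi]$ be the angle between $\bb_-$ and $\bb_+$. If $\vartheta<\pi$ and $c_s\ge c_A/10$, there is a viscous contact wave from $u_-$ to $u_+$ to which Theorem \ref{main} applies, and $t^{1/4}\|u-U(\cdot/\sqrt t)\|_{L^\infty}$ tends to a positive limit. If $\vartheta=\pi$, there is no viscous contact wave from $u_-$ to $u_+$.
\end{Thm}

\begin{Rem}
Let $pv=R\theta$, with $c_p(\theta)$ nondecreasing. Then $v_h=R/(pc_p)>0$ and $v_{hh}\le0$. So $\Delta>0$ as soon as $\sw_+\ne\sw_-$ or $c_p(\theta_+)\ne c_p(\theta_-)$, and the rate $t^{-1/2}$ of \cite{LWX} fails in these cases. Case (c) contains the polytropic gas with $\mu_2,\kappa$ proportional to $\theta$. For a polytropic gas with adiabatic exponent $\gamma$, the condition $c_s\ge c_A/10$ holds whenever $\bb_0^2+|\bb|^2\le99\gamma p$.
\end{Rem}

\begin{Rem}
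The results are local and one-dimensional. By \eqref{data}, the initial layer is wide and is accompanied by its radiation, of amplitude $O(T^{-1/4})$. No condition is imposed on the mass of the perturbation. For vortex sheets with other transport laws our proof still gives (F) for any profile, but we have not verified (S). We do not know whether the condition on $c_s$ can be removed. It controls the coupling responsible for the parametric instability of long Alfv\'en wave trains \cite{Gol}.
\end{Rem}

\section{General systems}
In this section we prove Theorem \ref{main}. We put $\sigma=\beta/25\le10^{-4}$ and fix an integer $N\ge20/\sigma$. Unless another argument is shown, $\lambda_k,l_k,r_k,\nu_k$ are evaluated at $\ub$, and $D_k=\p_t+\lambda_k\p_x$.

\subsection{Reformulated system}
Let $\cR=\ub_t+(f(\ub)-B(\ub)\ub_x)_x$ and $\cE=\int_{-\infty}^x\cR$. The perturbation $z=u-\ub$ and its anti-derivative $\Phi=\int_{-\infty}^xz$ satisfy
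\begin{equation}\label{Phi}
\Phi_t+f(u)-f(\ub)=B(u)u_x-B(\ub)\ub_x-\cE .
\end{equation}
The $k$-th front is located at $x_k=c_kt+e_k\sqrt t+y_k^*$, and we put $x_0=0$, $L_0=\sqrt t$. Let $d_k=t^{1/2}+|x-x_k|$ if $k$ is LD, and $d_k=t^{2/3}+|x-x_k|$ if $k$ is GN. Define
\[
\eta_k=\frac{x-x_k}{t^{2/3}},\qquad Z_k=t^{-1/3}\jb{\eta_k}^{-1},\qquad
G_k=\sum_{L\in\{L_k,\,t^{2/3}\}}\frac1L\Big\langle\frac{x-x_k}L\Big\rangle^{-3/2},
\]
and $Z=\sum Z_k$, $G=\sum G_k$. Then $\int G_k\,dx\le C$, $Z_k^2\le G_k$ and $Z\le C\tau^{-1/3}$. For $|\eta_k|\ge1$, $G_k$ is comparable to $t^{-2/3}\jb{\eta_k}^{-3/2}$. Outside $\Gamma_k'$ we have $Z_k\le C\tau^{-2/3}$. We also set
\[
\omega=|\ub_t|+|\ub_x|+|\ub_{xx}|,\qquad \omega_0=|\ub_t|+|\lambda_0||\ub_x|+|\p_x\lambda_0|\le C\omega .
\]

\begin{Lem}\label{lem:ans}
For large $t$ the following hold.
\begin{itemize}
\item[(i)] $|\p_x^i(\ub_x,\ub_t)|\le C_i\big(\tau^{-1/3}+(t+x^2)^{-1/4}\big)^{i+2}$ for $i\ge0$.
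\item[(ii)] $\omega\le Ct^{-1/4}G$ in the LD cones with $k\ne0$, and $\omega\le C(t^{-1/2}e^{-c\xi^2}+t^{-1/3}G)$ elsewhere. Moreover $|\cR|\le Ct^{-2/3}G$ and $|\cE|\le C(t^{\sigma-1}+\sum_{k\ne0}d_k^{-1})$.
\item[(iii)] In $\Gamma_0$, $\omega_0\le Ct^{-1/3}G$ and $|\cR|\le Ct^{\sigma-3/2}$.
\item[(iv)] In $\Gamma_k$, $|D_k\ub|+|\ub_{xx}|+|\ub_x|^2\le C(t^{-1}e^{-c\xi^2}+t^{-5/4})$. If $k$ is LD, then $\lambda_k=c_k+O(t^{-1/2})$ and $l_k\cE=O(t^{\sigma-1})$ there. If $k$ is GN, then, with a dot denoting $\p_t$ at fixed $y$,
\[
\lambda_k=c_k+a_k+\frac{e_k}{2\sqrt t}+O(d_k^{-1}+t^{-3/2}d_k),\qquad
l_k\cE=\dot\phi_k+\tfrac12a_k^2-\nu_k(u_\pm)a_{k,y}+O(t^{\sigma-1}).
\]
\end{itemize}
\end{Lem}

\begin{proof}
If $k\neq0$ is LD, then $\dot\phi_k=\nu_k(u_\pm)a_{k,y}$, $|\p_y^ia_k|\le Cd_k^{-1/2-i}$ and $d_k^{-3/2}\le Ct^{-1/4}G_k$. If $k$ is GN, \eqref{HL} gives $|\psi_{k,y}|\le Cd_k^{-1/2}$ and, as measures, $|\psi_{k,yy}|\le C(t^{-1/3}\delta_{y_k^*}+d_k^{-3/2})$. In this case $\dot\phi_k$ is the Gaussian average of $-\frac12\psi_{k,y}^2$ plus $L_k\dot L_ka_{k,y}$, and we obtain
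\[
|\p_y^{i+1}a_k|+t^{1/3}|\p_y^i\dot a_k|\le Ct^{-1/3}L_k^{-i}G_k .
\]
In both cases
\[
|a_k|\le Cd_k^{-1/2},\qquad |\dot\phi_k|+|a_{k,y}|\le Cd_k^{-1},\qquad \int|a_{k,y}\dot\phi_k|\,dy\le Ct^{-1}.
\]
Outside $\Gamma_k'$ we have $a_k=\psi^{\rm in}_{k,y}+O(t^{-1})$ and $|\p_y^i(a_{k,y},\dot a_k)|\le C\tau^{-3/2-i}$. Since $U_1(\pm\infty)=\sum m_kr_k(u_\pm)/c_k$, it follows that
\begin{equation}\label{ut}
|\p_x^i\tilde u|\le C\jb{\xi}t^{-1-i/2},\qquad|\tilde u_t|\le Ct^{-3/2}\qquad\text{in }\Gamma_0 .
\end{equation}
The definition of $e_k$ gives
\begin{equation}\label{drift}
\sum_{j\ne k,\ jk>0}a_j\,(\nabla\lambda_k\cdot r_j)(u_\pm)=\frac{e_k}{2\sqrt t}+O(t^{-3/2}d_k)\qquad\text{in }\Gamma_k,\ k\ne0 .
\end{equation}
Recall that $\lambda_0(U)=0$, and that $\lambda_k(u_\pm+R_k)=c_k$ for LD fields. All the statements that do not involve $\cR$ or $\cE$ now follow by differentiating \eqref{ansatz}.

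On $\pm x\ge0$ the residual of $u^\pm$ is $\cR^\pm=\p_x\cE^\pm-\sum R_k''a_{k,y}\dot\phi_k$, where
\[
\cE^\pm=f(u^\pm)-B(u^\pm)u^\pm_x+\sum_{\pm k>0}\Big[R_k'\dot\phi_k-\Big(c_k+\frac{e_k}{2\sqrt t}\Big)R_k\Big].
\]
With eigenvectors and $f''$ taken at $u_\pm$,
\[
f(u^\pm)-\sum c_kR_k=\sum_k\big[f(u_\pm+R_k)-c_kR_k\big]+\sum_{j<k}a_ja_k\big(f''(r_j,r_k)+O(|a|)\big).
\]
The square bracket vanishes if $k$ is LD. If $k$ is GN, it is $O(a_k^2)$, with $k$-th component $\frac12a_k^2+O(|a_k|^3)$. Hence $|\cE^\pm|\le C(t^{-1}+\sum_{k\neq0} d_k^{-1})$ and $|\cR^\pm|\le Ct^{-2/3}\sum_{k\ne0}G_k$. By \eqref{drift} and the identity $l_kf''(r_j,r_k)=\nabla\lambda_k\cdot r_j$,
\[
l_k(u_\pm)\cE^\pm=\dot\phi_k+\tfrac{\gamma_k}2a_k^2-\nu_k(u_\pm)a_{k,y}+O(t^{-1})\qquad\text{in }\Gamma_k .
\]
Here $l_k(u_\pm)$ may be replaced by $l_k(\ub)$, because $|\ub-u_\pm||\cE^\pm|$ is $O(t^{-1/4}t^{-3/4})$ in the LD case and $O(t^{-1/3}t^{-2/3})$ in the GN case.

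Finally, \eqref{prof} and \eqref{ut} give $\cR=O(\jb{\xi}t^{-3/2})$ for $|\xi|\le t^{\sigma/3}$. For $\pm\xi\ge t^{\sigma/3}$, the difference $\ub-u^\pm$ and its derivatives are $O(e^{-c\xi^2})$. Thus $|\cR-\cR^\pm|\le Ct^{\sigma-3/2}\jb{\xi}^{-2}$ on $\pm x\ge0$. Since $\cE^\pm(0,t)=O(t^{-1})$, integration gives $\cE=\cE^\pm+O(t^{\sigma-1})$ there. This proves the remaining statements.
\end{proof}

\subsection{Diagonalized system}
For small $z$, define $s_k$ by $z=\sum_kR_k(s_k;\ub)$, so that $s_k=l_kz+O(|z|^2)$. Put
\[
\cC=\sum_{i\ne k}|s_i||s_k|,\qquad \cN=|z_{xx}|+(|z|+|z_x|+\omega)|z_x|+\omega|z|+|\cR| .
\]
Then $D_ks_k=O(\cN)$. To remove the off-diagonal viscous terms, we set
\[
\pi_j=\sum_{k\ne j}\frac{l_jB(\ub)r_k}{\lambda_k-\lambda_j}s_k,\qquad w_j=s_j+\pi_{j,x},\qquad b_j=l_j\Phi+\pi_j .
\]
Indeed,
\begin{equation}\label{pi}
D_j\pi_j=-\sum_{k\ne j}l_jB(\ub)r_k\,s_{k,x}+O(\cN).
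\end{equation}
The new variables are related by
\begin{equation}\label{rel}
\begin{gathered}
w_j=s_j+O(|z_x|+\omega|z|),\qquad w_{j,x}=s_{j,x}+O(\cN),\qquad b_{j,x}=w_j+l_{j,x}\Phi+O(|z|^2),\\
b_{j,xx}=s_{j,x}+O\big(\cN+(|\ub_{xx}|+|\ub_x|^2)|\Phi|\big).
\end{gathered}
\end{equation}
Multiplying \eqref{Phi} by $l_j$ and using \eqref{pi}, we get
\begin{equation}\label{beq}
D_jb_j=\nu_js_{j,x}-\tfrac12l_jf''(z,z)+(D_jl_j)\Phi-l_j\cE+O(\cN+|z|^3).
\end{equation}

Next, let $f_k(s;\ub)=f(\ub+R_k)-f(\ub)$. Then
\[
f(u)-f(\ub)=\sum_kf_k(s_k;\ub)+O(\cC),\qquad \p_sf_k=\lambda_k(\ub+R_k)\,\p_sR_k,\qquad f_0=\lambda_0R_0 .
\]
Let $H_j(s)=\int_0^s(\lambda_j(\ub+R_j)-\lambda_j)\,ds=O(s^2)$, so that $H_j=0$ for LD fields. Differentiate \eqref{Phi} in $x$, multiply by $(\p z/\p s)^{-1}$, and move this matrix under the derivative in the viscous term and in the $O(\cC)$ term. After adding the $x$-derivative of \eqref{pi}, we obtain
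\begin{equation}\label{weq}
D_jw_j+\p_xH_j(w_j)=(\nu_jw_{j,x})_x+\p_xg_j+h_j,\qquad |g_j|\le C(\cC+\cN),
\end{equation}
where
\begin{equation}\label{h}
h_j=-\sum_{k\ne0}l_j(\lambda_kr_k)_x\,s_k
+O\Big(\omega_0|z|+\omega|z|\sum_{k\ne0}|s_k|+(|z_x|+\omega)(\cC+|z_x|+\omega|z|)+|\cR|\Big).
\end{equation}
There is no term of size $\omega|s_0|$ in \eqref{h}, because $f_0=\lambda_0R_0$. Since $\nu_0$ is diagonal, the scalar arguments below apply to each component of $w_0$ and $b_0$.

\subsection{A priori estimates}
The standard local theory \cite{K} gives a unique solution with $z\in C_tH^N$. It continues as long as $u$ stays in a compact subset of the state space and $\|z\|_{H^N}$ stays bounded. The same energy estimates with truncated weights show that $\jb{x}^Nz\in C_tH^N$. On an interval $[T,T^*]$ we make the a priori assumptions
\begin{align}
&|w_j|\le t^{5\sigma}Z_j,\qquad |z_x|+|z_{xx}|\le\tau^{15\sigma-1/3}Z\qquad\text{on }\R,\label{A1}\\
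&|w_j|\le t^{3\sigma-2/3}\qquad\text{for }j\ne0,\ |\xi|\le2t^\sigma,\label{A2}\\
&|\Phi|\le t^{1/4+\sigma}\ \text{ in the GN cones},\qquad|\Phi|\le t^\beta\ \text{ elsewhere},\label{A3}\\
&|z|\le t^{\beta-1/2}\ \text{ in the LD cones},\qquad|z_x|\le t^{-5/6}\ \text{ in }\Gamma_0 .\label{A4}
\end{align}
The LD cones include $\Gamma_0$. By \eqref{rel} and \eqref{A1}, $|z|\le Ct^{5\sigma}Z$.

\begin{Prop}\label{prop}
Under the assumptions of Theorem \ref{main}, with $T$ sufficiently large, \eqref{A1}--\eqref{A4} on $[T,T^*]$ imply the same inequalities with all right-hand sides halved.
\end{Prop}

\begin{proof}
The notation $o(\cdot)$ refers to $T\to\infty$, uniformly in $(x,t)$, in $T^*$ and in the solution. By \eqref{data}, the initial values of $z$ and $\Phi$ are negligible in all the estimates. When values for $t<T$ are needed, we extend $\Phi,z,b_j,w_j$ as constants in time.

\medskip
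\textbf{Step 1. Gain from differentiation.}
Let
\[
\mu=\tau^{8\sigma-1/3}+(t+x^2)^{-1/4},\qquad\varpi=\mu^{-2N}\tau^{-2},
\]
and in this step let $\|\cdot\|$ be the norm of $L^2(\varpi\,dx)$. By \eqref{A1} and Lemma \ref{lem:ans}(i), $|V_t|+|V_x|+|\nabla_{x,t}\log\varpi|\le C\mu^2$. Put $W_m=\p_x^mV$, $\mathcal A=(A^0)^{-1}A^1$ and $\mathcal B=(A^0)^{-1}\diag(0,B^{II})$. For $m=N-1,N$,
\[
\p_tW_m+\mathcal AW_{m+1}=(\mathcal BW_{m+1}+F_m')_x+F_m .
\]
Here $F_m'$ has zero first block, and $F_m,F_m'$ are sums of products of at least two derivatives of $V$, of total order $m+1$.

Divide $\R$ into intervals of length comparable to $1/\mu$. On each, rescale $x$ by $1/\mu$, and $V$ minus a constant by $\mu$. The rescaled gradient is bounded. The Gagliardo--Nirenberg inequalities on the unit interval give, after summation,
\begin{equation}\label{GN}
\|\mu^{-1}(F_m,F_m')\|\le C\|\mu W_m\|+C\|\mu^{m+2}\|,\qquad
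\|\mu W_{N-1}\|\le\epsilon\|W_N\|+C_\epsilon\|\mu^{N+1}\|
\end{equation}
for every $\epsilon>0$. Testing the equation with $\varpi A^0W_m$ therefore yields
\[
\frac d{dt}\int\varpi A^0W_m\cdot W_m+c\|W^{II}_{m+1}\|^2\le C\|\mu W_m\|^2+C\|\mu^{m+2}\|^2 .
\]
By the theorem of Shizuta and Kawashima \cite{SK}, (H2) and (H3) imply that for each $V$ there is a skew-symmetric matrix $\Sigma$ with $Y\cdot\Sigma\mathcal AY\ge c|Y|^2-C|Y^{II}|^2$ for all $Y$. A partition of unity makes $\Sigma$ smooth in $V$. Since $\p_tW_{N-1}=-\mathcal AW_N+\mathcal BW_{N+1}+F_{N-1}+F_N'$, an integration by parts gives
\[
\frac d{dt}\int\varpi W_N\cdot\Sigma W_{N-1}+c\|W_N\|^2\le C\big(\|(W_N^{II},W_{N+1}^{II})\|^2+\|\mu W_{N-1}\|^2+\|\mu^{N+1}\|^2\big).
\]
Add a small multiple of this inequality to the previous two, and use \eqref{GN}. The resulting energy is equivalent to $\|(W_{N-1},W_N)\|^2$. It is bounded at $t=T$, and its derivative is at most $C\|\mu^{N+1}\|^2\le Ct^{-3/2}$. Hence $\|W_N\|\le C$. Interpolation with $|V|\le C$ on the same intervals gives
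\[
|\p_x^iu|\le C(\tau^{2/N}\mu)^i\qquad(i<N).
\]

Let $F$ be a smooth function of $u$, $\ub$, $\ub_t$, $U(\xi)$ and their $x$-derivatives up to order three. Then $|\p_x^{N-4}F|\le C\tau^2\mu^{N-4}$. Interpolating between $F$ and $\p_x^{N-4}F$, we find
\begin{equation}\label{gain}
|\p_x^iF(x,t)|\le C\ell^{-i}\sup_{|x'-x|\le\ell}|F(x',t)|+C\tau^{-10}\qquad\text{for }i\le3,\quad 1\le\ell\le\tau^{-\sigma}\mu^{-1}.
\end{equation}
We may take $\ell=c\tau^{1/4-\sigma}$ everywhere, and $\ell=c\tau^{1/3-9\sigma}$ for $|x|\ge t^{2/3}$. For $|x|\le t^{2/3}$, \eqref{A4} and \eqref{gain} give $|z_x|\le t^{-5/6}$ and $|z_{xx}|\le Ct^{\sigma-13/12}$. Thus, on all of $\R$,
\begin{equation}\label{dz}
|\p_x^iz|\le C\tau^{-i(1/3-9\sigma)}t^{5\sigma}Z\qquad(i\le2).
\end{equation}
This improves the second inequality of \eqref{A1}. It also gives
\begin{equation}\label{flat}
|s_j|\le C\tau^{14\sigma-2/3}\ \text{ outside }\Gamma_j',\qquad
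\cN+|z|^3\le Ct^{23\sigma-1}+Ct^{-1/2}e^{-c\xi^2}|z| .
\end{equation}

\medskip
\textbf{Step 2. Equations for the anti-derivatives.}
With the Gaussian of Lemma \ref{lem:ans}, set
\[
\Theta=t^{-\beta}e^{-c\xi^2}\big(|\Phi|+\sqrt t\,|z|\big)\le Ce^{-c\xi^2/2}.
\]
In $\Gamma_k$, \eqref{flat} gives $l_kf''(z,z)=\gamma_ks_k^2+O(t^{19\sigma-1})$. If $k$ is GN, then also $b_{k,x}=s_k+O(t^{14\sigma-2/3})$. So \eqref{beq}, \eqref{rel} and Lemma \ref{lem:ans}(iv) give
\begin{equation}\label{own}
D_kb_k+\tfrac{\gamma_k}2b_{k,x}^2-\nu_kb_{k,xx}+l_k\cE=O\big(t^{23\sigma-1}+t^{\beta-1}\Theta\big)\qquad\text{in }\Gamma_k .
\end{equation}
Outside $\Gamma_j'$, \eqref{gain} gives $|w_{j,x}|\le C(t^{14\sigma-1}+G_0)$. Therefore \eqref{beq} and Lemma \ref{lem:ans}(ii) give
\[
|D_jb_j|\le C\Big(t^{23\sigma-1}+\sum_{k\ne j}(t^{10\sigma}G_k+d_k^{-1})+t^{\beta-1/2}\Theta\Big)\qquad\text{outside }\Gamma_j' .
\]
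A backward $j$-characteristic that starts outside $\Gamma_j'$ stays outside, and it crosses the other fronts transversally. On each dyadic time interval $[t',2t']$, the integral of $G_k+d_k^{-1}$ along it is thus $O(\log t')$. Consequently
\begin{equation}\label{trans}
|b_j(x,t)|\le Ct^{23\sigma}+Ct^\beta\int_T^t t'^{-1/2}\,\Theta\,dt'\qquad\text{outside }\Gamma_j',
\end{equation}
where the integral is taken along the characteristic. On such a curve $\int t'^{-1/2}e^{-c\xi^2/4}dt'\le C$. If $x$ is upstream, $|\xi|$ increases backward along the curve, and so
\begin{equation}\label{up}
|b_j|\le Ct^{23\sigma}+Ct^\beta e^{-c\xi^2/4}\qquad\text{for }jx<0 .
\end{equation}

\medskip
\textbf{Step 3. The layer on the slow time scale.}
We claim that $\Theta=o(1)$. Otherwise there are $T_n\to\infty$, corresponding solutions, and points $(x_n,t_n)$ at which $\Theta\ge\epsilon>0$. Then $x_n/\sqrt{t_n}$ is bounded. Let $\Phi^n(x,t)=t_n^{-\beta}\Phi(\sqrt{t_n}\,x,t_nt)$, and rescale $b_0$ in the same way. On compact subsets of $\R\times(0,1]$, for large $n$, we have $|\Phi^n|+\sqrt t|\Phi_x^n|\le2t^\beta$, and the rescaled $\ub$ converges to $U(x/\sqrt t)$ in $C^1$.

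By \eqref{own}, $b_0^n$ solves uniformly parabolic scalar equations with locally bounded right-hand sides. By the interior $W^{2,1}_q$ estimate and the Sobolev embedding \cite{LSU}, $b_0^n$ and $b_{0,x}^n$ converge locally uniformly along a subsequence. For $j\ne0$, \eqref{flat} gives $l_j\Phi_x^n\to0$.

Let $t_n'\to t'\in(0,1]$. The functions $\Phi^n(\cdot,t_n')$ are locally equi-Lipschitz. Every limit point has the same $0$-component and satisfies $l_j\Phi_x=0$ for $j\neq0$. By \eqref{up}, it also satisfies $l_j\Phi\to0$ upstream. By (L) the limit point is unique. Hence $\Phi^n$ converges locally uniformly, and by \eqref{rel} so does $\Phi_x^n$.

Multiply \eqref{Phi} by $l_0(\ub)$. In $\Gamma_0$,
\[
l_0\big(f(u)-f(\ub)\big)+l_0\cE=\lambda_0l_0z+O(t^{19\sigma-1}),
\]
and the nonlinear part of the viscous term is $O(t^{-1})$. By \eqref{ut}, $\sqrt t\,\lambda_0(\ub)\to\nabla\lambda_0\cdot U_1$ for bounded $\xi$. So the limit of $\Phi^n$ solves \eqref{slow}. It vanishes by (S), which contradicts $\Theta(x_n,t_n)\ge\epsilon$.

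\medskip
\textbf{Step 4. The linearly degenerate cones.}
Now $\Theta\le o(1)e^{-c\xi^2/4}$, and \eqref{trans} gives $b_j=o(t^\beta)$ outside $\Gamma_j'$. If $k$ is LD, \eqref{own} reads $D_kb_k-\nu_kb_{k,xx}=o(t^{\beta-1})$ in $\Gamma_k$. By the maximum principle, $b_k=o(t^\beta)$ there too. This improves the second inequality of \eqref{A3}.

In the frame of speed $c_k$ the drift is $O(t^{-1/2})$. The interior estimate on parabolic cylinders of radius $c\sqrt t$ gives
\[
t^{1/2}|b_{k,x}|+t^{3/4}[b_{k,x}]_{C_x^{1/2}}=o(t^\beta)\qquad\text{within distance }\sqrt t\text{ of }\Gamma_k' .
\]
With \eqref{rel} and \eqref{flat}, this shows that $z=o(t^{\beta-1/2})$ in $\Gamma_k$.

Take $\ell=ct^{1/4-\sigma}$. By \eqref{rel}, the oscillation of $w_0$ over an interval of length $2\ell$ centered in $\Gamma_0'$ is at most $Ct^{\beta-3/4}\ell^{1/2}$. Applying \eqref{gain} to $w_0$ minus a constant gives $|w_{0,x}|\le Ct^{\beta+\sigma-7/8}$ in $\Gamma_0'$. Outside $\Gamma_j'$, \eqref{gain} gives $|w_{j,x}|\le Ct^{6\sigma-11/12}$. Thus $z_x=o(t^{-5/6})$ in $\Gamma_0$, and \eqref{A4} is improved.

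\medskip
\textbf{Step 5. The genuinely nonlinear cones.}
Let $k$ be GN and $\nu=\nu_k(u_\pm)$. Let $\hat\chi$ be a smooth function of $x/t$ that equals $1$ on $\Gamma_k'$ and is supported in $\Gamma_k$. Regard $\Psi=\phi_k+\hat\chi b_k$ as a function of $(y,t)$. We claim that
\begin{equation}\label{HJ}
\Psi_t+\tfrac12\Psi_y^2-\nu\Psi_{yy}=O(t^{\beta-1})\qquad\text{on }\R .
\end{equation}
For $\phi_k+b_k$ in $\Gamma_k$, this follows from \eqref{own} and Lemma \ref{lem:ans}(iv), since $|b_{k,x}|\le Ct^{14\sigma}d_k^{-1/2}$ and $|b_{k,xx}|\le Ct^{14\sigma-2/3}$. Outside $\Gamma_k'$, $\phi_k$ alone satisfies \eqref{HJ}. In the transition region $b_k=O(t^\beta)$ and $|a_k|+|b_{k,x}|=O(t^{-1/2})$. So $\dot b_k-\nu b_{k,yy}=O(t^{\beta-1})$ there, and the cutoff preserves \eqref{HJ}.

We use the Cole--Hopf semigroup \cite{Hopf},
\[
S_s\psi=-2\nu\log\big(e^{\nu s\p_y^2}e^{-\psi/2\nu}\big).
\]
It is a contraction in the uniform distance, it preserves upper bounds on $\psi_{yy}$, and $(S_s\psi)_{yy}\le1/s$. By \eqref{HJ} and the comparison principle,
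\begin{equation}\label{comp}
\|\Psi(t)-S_s\Psi(t-s)\|_{L^\infty}\le C\int_{t-s}^tt'^{\beta-1}dt'\qquad(s\le t-T).
\end{equation}
We also have
\[
-C\log t\le S_t\psi_k^{\rm in}-\psi_k(t)\le Ct^{1/4}.
\]
For the upper bound, center the Gaussian integral at the minimizer in the definition of $\psi_k$, and use Jensen's inequality and $\psi_k^{\rm in}\in\dot C^{1/2}$. For the lower bound, replace the exponent by its extreme value on $|y-y'|\le t$, and use the Gaussian decay on the rest of the line. Since $|\phi_k-\psi_k|\le Ct^{-1/3}L_k=Ct^{1/4}$, \eqref{comp} with $s=t-T$ gives
\begin{equation}\label{Psi}
|\Psi-\psi_k|\le Ct^{1/4};\qquad\text{if }m_k=0,\text{ then }|\Psi|\le Ct^\beta .
\end{equation}
In particular $|b_k|\le Ct^{1/4}$, which completes the improvement of \eqref{A3}.

We turn to the gradient. Given $r>0$, apply \eqref{comp} with $s=\min(t/2,\,rt^{(1-\beta)/2},\,t-T)$. If $s=t-T$, we use $\Psi_{yy}(\cdot,T)\le C/T\le C/t$; otherwise we use $(S_s\psi)_{yy}\le1/s$. The result is
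\[
\Psi(y+r)-2\Psi(y)+\Psi(y-r)\le Cr^2/t+Crt^{(\beta-1)/2}.
\]
So the forward difference quotient with step $2r$ exceeds the one with step $r$ by at most $C(r/t+t^{(\beta-1)/2})$, and the reverse holds for backward quotients. Sum over dyadic steps, and use $|\Psi_{yy}|\le t^{-1/2}$ for the last step, of size one. For $1\le r\le t$ we get
\begin{equation}\label{quot}
\frac{\Psi(y+r)-\Psi(y)}r-C\Big(\frac rt+t^{\beta-1/2}\Big)\le\Psi_y(y)\le\frac{\Psi(y)-\Psi(y-r)}r+C\Big(\frac rt+t^{\beta-1/2}\Big).
\end{equation}
Take $r=t^{5/8}$ and use \eqref{Psi}. Since $\psi_{k,y}$ is $(C/t)$-Lipschitz on each side of its shock,
\begin{equation}\label{grad}
\sup_y|\Psi_y|=\sup_y|\psi_{k,y}|+O(t^{-3/8}),\qquad|\Psi_y-\psi_{k,y}|\le Ct^{-3/8}\ \text{ for }|x-x_k|\ge t^{5/8}.
\end{equation}
The second bound also holds with $a_k$ in place of $\Psi_y$. If $m_k=0$, the choice $r=\sqrt t$ gives $|\Psi_y|\le Ct^{\beta-1/2}$.

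In $\Gamma_k'$ we have $b_{k,x}=\Psi_y-a_k$. Together with \eqref{A4} and \eqref{flat}, we have shown that
\begin{equation}\label{core}
|z|\le Ct^{-3/8}+Ct^{-1/3}\sum_{k\text{ GN}}\mathbf 1_{\{|x-x_k|\le t^{5/8}\}}\qquad\text{on }\R .
\end{equation}

\medskip
\textbf{Step 6. Weighted estimates away from the fronts.}
On the intervals in \eqref{core}, $G\ge cL_k^{1/2}t^{-15/16}=ct^{1/48-2/3}$. Elsewhere $|z|\le C(t^{-3/8})^{1/4}(t^{5\sigma}Z)^{3/4}$, and outside the cones $Z\le C\tau^{-1/12}G^{1/2}$. Hence
\[
|z|\le C\tau^{-1/100}G^{1/2}.
\]
As in the proof of \eqref{dz}, it follows that $|\p_x^iz|\le C\tau^{-i/3}G^{1/2}$ for $i=1,2$. By \eqref{flat}, $\cC\le C\tau^{14\sigma-2/3}|z|$. Lemma \ref{lem:ans}, \eqref{A4} and \eqref{core} give $\omega|z|\le Ct^{-2/3}G$ outside $\Gamma_0$, and $\omega_0|z|\le Ct^{-2/3}G$ inside. Inserting these bounds and \eqref{A2} into \eqref{weq} and \eqref{h}, we find
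\begin{equation}\label{gh}
|g_j|\le C\tau^{-2/3}G^{1/2},\qquad
\hat h_j:=|h_j|+|\lambda_{j,x}w_j|\le Ct^{-2/3}G\,\big(1+t^{3\sigma}\mathbf 1_{\{|\xi|\le t^\sigma\}}\big).
\end{equation}

For $j\ne0$ set
\[
\chi_j=\chi\big(2+\sgn(j)\,\xi t^{-\sigma}\big),\qquad
\tilde\eta_j=\frac{c_j}{t^{2/3}}\Big(\int_0^x\frac{dx'}{\lambda_j(U(x'/\sqrt t))}-t\Big),
\]
and set $\chi_0=0$, $\tilde\eta_0=\eta_0$. Then $D_j\chi_j\ge0$, and $\jb{\tilde\eta_j}$ is comparable to $\jb{\eta_j}$. Fix an even integer $q\ge2/\sigma$ and define
\[
Y_j=t^{3\sigma\chi_j-1/3}\jb{\tilde\eta_j}^{-1},\quad
P_j=\exp\Big(-\sum_{k\ne j}\sgn(j-k)\int_{-\infty}^xG_k\Big),\quad
\Omega_j=P_jY_j^{-q},\quad X_j=\frac{w_j}{Y_j}.
\]
The weight $P_j$ lies between two positive constants. Test \eqref{weq} with $q\Omega_jw_j^{q-1}$, integrate by parts, and absorb the terms containing $w_{j,x}$ into the dissipation. This gives
\begin{equation}\label{Lq}
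\frac d{dt}\int P_jX_j^q\le\int P_j\Big(K_jX_j^q+C\frac{g_j^2}{Y_j^2}X_j^{q-2}+C\frac{\hat h_j}{Y_j}|X_j|^{q-1}\Big),
\end{equation}
where
\[
K_j=D_j\log\Omega_j+C|\p_x\log\Omega_j|^2+C\big(|\p_x\log\Omega_j|+\omega\big)|w_j| .
\]
In the core $\jb{\eta_j}\le t^{1/24}$, \eqref{core} gives $|X_j|\le C$. The core therefore contributes at most $Ct$ to \eqref{Lq}.

Outside the core, put $\cG_j=t^{-1}+\sum_{k\ne j}G_k$. The quantity $D_j(t^{2/3}\tilde\eta_j)$ is $O(t^{-1/3})$ in $\Gamma_j$ and $O(t^{-1/4})$ elsewhere. Thus
\[
D_j\log Y_j\ge\big(-\tfrac13+\tfrac23-o(1)\big)t^{-1}.
\]
For $k\ne j$, the quantity $\sgn(j-k)D_j\int_{-\infty}^xG_k$ is at least $cG_k$ in $\Gamma_k$, and it is $O(t^{-7/6})$ elsewhere. Moreover $w_j=o(t^{-1/3})$ by \eqref{A1}, and
\[
|\p_x\log\Omega_j|+\omega\le Ct^{-2/3}+C\sum_{k\ne j}G_k+o(t^{-1/2})\mathbf 1_{\{|\xi|\le2t^\sigma\}} .
\]
Using \eqref{A2} for the last term, we conclude that $K_j\le-c\,\cG_j$ outside the core.

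In the same region, \eqref{gh} implies
\begin{equation}\label{gh2}
|g_j|/Y_j\le C\cG_j^{1/2}(t/\tau)^{1/4},\qquad\hat h_j/Y_j\le C\cG_j(t/\tau)^{1/4}.
\end{equation}
Indeed, in a cone $\Gamma_k$ with $k\ne j$ we have $G\le C\cG_j$ and $Y_j\ge ct^{3\sigma\chi_j-2/3}$. Elsewhere $G\le Ct^{-2/3}\jb{\eta_j}^{-3/2}$. There the two ratios are at most $C\tau^{-2/3}\jb{\eta_j}^{1/4}$ and $Ct^{-1}\jb{\eta_j}^{-1/2}$, and $c\tau/t\le\jb{\eta_j}\le C\tau t^{-2/3}$.

By \eqref{gh2} and Young's inequality, the exterior of the core contributes at most $C\int\cG_j(t/\tau)^{q/4}\le C$ to \eqref{Lq}. Hence $\int X_j^q\le Ct^2$. Since $|X_{j,x}|\le C$ by \eqref{gain}, we get $|X_j|\le Ct^\sigma$, that is,
\begin{equation}\label{wfinal}
|w_j|\le Ct^{\sigma+3\sigma\chi_j}Z_j .
\end{equation}
This completes the improvement of \eqref{A1}. It also shows that $|w_j|\le Ct^{\sigma-2/3}$ on the upstream boundary of the region in \eqref{A2}.

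\medskip
\textbf{Step 7. The layer on the fast time scale.}
In this step $j,k\ne0$, and $\hat D_j=\p_t+\lambda_j(U)\p_x$. In $\Gamma_0$ we have $|g_j|\le Ct^{\beta-1}$ by \eqref{flat}, so $|g_{j,x}|\le Ct^{\beta+\sigma-5/4}$ by \eqref{gain}. Using \eqref{h}, \eqref{A4}, \eqref{ut} and Lemma \ref{lem:ans}(iii), we can write \eqref{weq} for $|\xi|\le2t^{1/100}$ as
\begin{equation}\label{inner}
\hat D_jw_j-\nu_jw_{j,xx}=t^{-1/2}\sum_kC_{jk}(\xi)w_k+\mathcal F_j,\qquad|\mathcal F_j|\le Ct^{-6/5}.
\end{equation}
We first show that the viscous term is negligible. Put
\[
\zeta_j=w_{j,x}-t^{-1/2}\sum_{k\ne j}\frac{C_{jk}w_k}{\lambda_j(U)-\lambda_k(U)} .
\]
When we differentiate \eqref{inner}, the terms $C_{jk}w_{k,x}$ with $k\ne j$ cancel in the equation for $\zeta_j$. By \eqref{gain}, $|\mathcal F_{j,x}|\le Ct^{\sigma-1.45}$ and $|w_{k,xx}|\le Ct^{7\sigma-7/6}$. Hence
\[
|\hat D_j\zeta_j-\nu_j\zeta_{j,xx}|\le Ct^{-1/2}e^{-c\xi^2}|\zeta_j|+Ct^{-1.44}\qquad\text{for }|\xi|\le t^{1/100}.
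\]
At $|\xi|=t^{1/100}$ we have $\mu\le Ct^{-0.255}$, so \eqref{gain} gives $|\zeta_j|\le Ct^{-0.92}$ on both lateral boundaries. For large constants $K$ and $K'$, the function
\[
K't^{-0.92}\exp\Big(\sgn(j)\Big[K\int_0^\xi e^{-cs^2}ds+\xi t^{-1/100}\Big]\Big)
\]
is a strict supersolution that dominates the boundary values. So $|w_{j,x}|\le Ct^{-0.92}$ in the whole region. By \eqref{gain} again, $|w_{j,xx}|\le Ct^{-7/6}$ for $|\xi|\le2t^\sigma$. Thus
\begin{equation}\label{char}
\hat D_jw_j=t^{-1/2}\sum_kC_{jk}w_k+O(t^{-7/6})\qquad\text{for }|\xi|\le2t^\sigma .
\end{equation}
A characteristic crosses this region in time $O(t^{1/2+\sigma})$. The integrated error in \eqref{char} and the upstream value from \eqref{wfinal} are therefore both $O(t^{\sigma-2/3})$. Outside $|\xi|\le R$, the coupling terms change $w_j$ by at most $Ce^{-cR^2}t^{3\sigma-2/3}$.

Suppose that \eqref{A2} cannot be halved along a sequence $T_n\to\infty$. Moving along a characteristic, we then find $j$ and points $(x_n,t_n)$, with $x_n/\sqrt{t_n}$ bounded, at which $|w_j|\ge\frac14t_n^{3\sigma-2/3}$. Let
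\[
w^n(\xi,s)=t_n^{2/3-3\sigma}\,w\big(\sqrt{t_n}\,\xi,\ t_n+\sqrt{t_n}\,s\big),\qquad s\le0 .
\]
Every weak-$*$ limit of $w^n$ is a bounded solution of \eqref{fast} with Gaussian decay upstream. By (F), $w^n\rightharpoonup0$.

Let $k\ne j$, and consider a compact arc of the backward $j$-characteristic through $(x_n/\sqrt{t_n},0)$. By \eqref{char}, on this arc $w_k^n$ differs by $O(\epsilon)$ from its average over backward $k$-characteristic segments of length $\epsilon$. The two families of curves are transversal. So the integral of this average along the arc, against a continuous weight, tends to zero by weak convergence. Letting $\epsilon\to0$, we get the same conclusion for $w_k^n$ itself. Now integrate \eqref{char} along the $j$-characteristic, remove $C_{jj}$ by a bounded integrating factor, and use the Gaussian decay of $C_{jk}$ outside the arc. We obtain $w_j^n(x_n/\sqrt{t_n},0)\to0$, a contradiction. This improves \eqref{A2} and proves the proposition.
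\end{proof}

\textbf{The proof of Theorem \ref{main}.}
By \eqref{data}, the assumptions \eqref{A1}--\eqref{A4} hold at $t=T$ with halved right-hand sides. The corresponding weighted norms are continuous in time. While the assumptions hold, $u$ stays near the profile, and Step 1 and \eqref{A1} bound $\|z\|_{H^N}$. By Proposition \ref{prop}, the solution is global and all the estimates above hold for $t\ge T$.

Outside the cones $\Gamma_k'$ with $k\ne0$ we have $\ub-U=O(t^{-1/2})$, and $z=O(t^{\beta-1/2})$ by \eqref{A4} and \eqref{flat}. In $\Gamma_k'$,
\[
u-U=O(t^{\beta-1/2})+r_k(u_\pm)\times\begin{cases}a_k,&k\text{ LD},\\ \Psi_y,&k\text{ GN}.\end{cases}
\]
In the LD case, $|r_k(u_\pm)|\sup|a_k|=A_kt^{-1/4}$ by scaling. In the GN case, \eqref{HL} gives $|r_k(u_\pm)|\sup|\psi_{k,y}|=A_kt^{-1/3}$, and we apply \eqref{grad}. If $m_k=0$, then $a_k=0$ and $\Psi_y=O(t^{\beta-1/2})$. This proves the theorem. \qed

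\section{Gas dynamics and magnetohydrodynamics}
\subsection{Preliminaries}
System \eqref{mhd} satisfies (H2) with $V^I=v$, $V^{II}=(\su,\sw,\bb,\theta)$ and $A^0=\diag(-p_v,1,I,vI,e_\theta/\theta)$. In these variables $\ker B$ is the $v$-direction, which is not an eigenvector because $p_v\ne0$. So (H3) holds. The same is true of the Navier--Stokes system. We shall verify (F) with the following criterion.

\begin{Lem}\label{lem:F}
Let $p_j(\xi)$ be weights that lie between positive constants and satisfy $|p_j'|\le C|U'|$. For a solution of \eqref{fast}, put $Q_j=(p_jw_j^2)_t+(p_j\lambda_jw_j^2)_\xi$. If $w$ is as in (F) and $\sum_jQ_j\le-c|U'||w|^2$, then $w=0$.
\end{Lem}

\begin{proof}
Integration along characteristics shows that $w_j=O(e^{-c\xi^2})$ upstream. Hence, for $0<\epsilon\le1$,
\[
E_\epsilon(t)=\int\sum_jp_jw_j^2\,e^{-\epsilon\sgn(j)\xi}\,d\xi
\]
is bounded on $(-\infty,0)$. Since $|Q_j|\le C|U'||w|^2$,
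\[
E_\epsilon'\le-c\epsilon E_\epsilon+\int\big(C\epsilon|\xi|e^{\epsilon|\xi|}-c\big)|U'||w|^2\,d\xi .
\]
For $R$ large and independent of $\epsilon$, the part $|\xi|\ge R$ of the integral is at most $\frac c2\epsilon E_\epsilon$. For $\epsilon$ small, the remaining part is nonpositive. So $E_\epsilon'\le-\frac c2\epsilon E_\epsilon$, and boundedness as $t\to-\infty$ forces $E_\epsilon=0$.
\end{proof}

For (S) we use the following observation. Let $\Psi$ solve a scalar equation $\Psi_t=a\Psi_{xx}+O(t^{-1/2})\Psi_x$ with smooth coefficients, where $a$ lies between positive constants. If $|\Psi|\le Ct^\beta$, then $\Psi=0$, because by the maximum principle
\begin{equation}\label{mp}
\sup|\Psi(\cdot,t)|\le\sup|\Psi(\cdot,t')|\to0\qquad\text{as }t'\to0 .
\end{equation}
By (L), it is enough to show in this way that $l_0\Phi=0$.

\subsection{Entropy waves and vortex sheets}
\textbf{The proof of Theorem \ref{gas}.}
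The two acoustic fields are GN by \eqref{eos}. The leaves of the contact field are the sets on which $p$ and $\su$ are constant. Take for the columns of $r_0$ the derivatives along a leaf with respect to $h$ and $\sw$. Then $l_0=(\theta\,dS,\,d\sw)$ and $\nu_0=\diag(\sk,\sa,\sa)$, so (H1) holds.

We may assume $\su=0$ on $\cM$. Let $p_*$ be the pressure there, and let $H=E+p_*v$, which equals $h+\frac12|\sw|^2$ on $\cM$. The constant covectors $dH,d\sw$ span the left eigenspace at every point of $\cM$. Thus \eqref{red} is the integrated form of
\begin{equation}\label{mix}
H_t=(\sk h_x+\sa\,\sw\cdot\sw_x)_x,\qquad\sw_t=(\sa\sw_x)_x .
\end{equation}

\emph{The profile.} For a smooth positive function $a$, the scalar equation $-\frac\xi2\rho'=(a(\rho)\rho')'$ has a monotone solution with any prescribed limits at $\pm\infty$ \cite{DP}. The equation shows that its derivatives are $O(e^{-c\xi^2})$. In case (a) this gives a self-similar solution of \eqref{mix} with $\sw$ constant. In case (b), \eqref{mix} reads $(H,\sw)_t=(\sa\,(H,\sw)_x)_x$, and we apply the scalar result on the segment from $(H_-,\sw_-)$ to $(H_+,\sw_+)$. This is Crocco's classical integral. In case (c), $\sw$ is an error function, and $h$ is found by integrating the linear equation $\sk h''+\frac\xi2h'=-\sa|\sw'|^2$. In all cases $h\ge\min h_\pm$.

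Use the coordinates $(v,\su,\sw,H)$. By \eqref{prof}, the last two components of $J$ must be $-\sa\sw'$ and $-\sk h'-\sa\sw\cdot\sw'$, the $\su$-component is a constant $P$, and the $v$-component has derivative $\frac\xi2v'$. Let $C_\pm>0$ be the sound speeds at $u_\pm$. The outgoing eigenvectors are multiples of $(\mp1/C_\pm,1,0,0)$. So \eqref{prof} is solved by choosing $P$ with
\[
P\Big(\frac1{C_+}+\frac1{C_-}\Big)=-\int\frac\xi2v'\,d\xi=\int v_h\big((\sk h')'+\sa|\sw'|^2\big)d\xi=\Delta .
\]
Both radiation coefficients are therefore nonzero if $\Delta\ne0$, and both vanish if $\Delta=0$.

\emph{Condition (F).} Let $\mathsf c(\xi)$ be the sound speed along the profile. System \eqref{fast} is equivalent to the acoustic system $\hat p_t+\mathsf c^2\hat\su_\xi=0$, $\hat\su_t+\hat p_\xi=0$. Its characteristic variables $\hat w_\pm=\hat\su\pm\hat p/\mathsf c$ satisfy
\[
\hat Q_\pm:=(\hat w_\pm^2)_t\pm(\mathsf c\hat w_\pm^2)_\xi=O(|U'||\hat w|^2),\qquad\hat Q_++\hat Q_-=0 .
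\]
Give them the weights $1\pm\varrho$, where $\varrho=\frac12\exp(-K\int_{-\infty}^\xi|U'|)$. Then
\[
\sum Q_j=\varrho\big(\hat Q_+-\hat Q_--K\mathsf c|U'||\hat w|^2\big),
\]
and Lemma \ref{lem:F} applies for large $K$.

\emph{Condition (S).} Let $\Phi^H,\Phi^\sw$ be the corresponding components of $\Phi$. In cases (a) and (c), the linearization of the integrated form of \eqref{mix} gives $\Phi^\sw_t=\sa\Phi^\sw_{xx}$, so $\Phi^\sw=0$ by \eqref{mp}. Then $\Phi_t^H=(\sk\Phi_x^H)_x$, so $\Phi^H=0$. In case (b), $\Psi=(\Phi^H,\Phi^\sw)$ solves
\[
\Psi_t=\sa\Psi_{xx}+(\nabla_{H,\sw}\sa\cdot\Psi_x)\,(H,\sw)_x .
\]
The last term is parallel to the segment that contains the profile. By \eqref{mp}, the components of $\Psi$ normal to this segment vanish, and then so does the remaining one.

Theorem \ref{main} now gives the stated rates. \qed

\subsection{Alfv\'en discontinuities}
\textbf{The proof of Theorem \ref{alf}.}
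By symmetry and Galilean invariance, we may assume that $\bb_0>0$, that the discontinuity has speed $+c_A=\bb_0/\sqrt v$, and that $\cM$ is the circle
\[
v=v_-,\qquad\theta=\theta_-,\qquad\su=0,\qquad\bb=|\bb_-|\,\mathbf t,\qquad\sw=-\sqrt v\,\bb .
\]
Here $\mathbf t=(\cos\rho,\sin\rho)$, we write $\mathbf n=(-\sin\rho,\cos\rho)$, and $u_-,u_+$ correspond to $\rho=0,\vartheta$.

\emph{The characteristic fields.} The entropy field is LD and has speed $0$ in the original frame. At constant $S$, the inviscid system is
\[
Y_t=(\su,\sw)_x,\qquad(\su,\sw)_t=(\nabla W(Y))_x,\qquad Y=(v,v\bb/\bb_0),\quad W=e(v,S)+\tfrac12v|\bb|^2 .
\]
If $W''\mathbf e=s^2\mathbf e$ and $|\mathbf e|=1$, the mode of speed $s$ has $r=(\mathbf e,-s\mathbf e)$ and $l=\frac12(\mathbf e,-\mathbf e/s)$. The vector $(0,\mathbf n)$ gives the two Alfv\'en fields, which are LD. On its orthogonal complement, in the basis $(1,0),(0,\mathbf t)$, the matrix $W''$ is positive definite and not diagonal, and its second diagonal entry is $c_A^2$. So its eigenvalues satisfy $c_s^2<c_A^2<c_f^2$. Its eigenvectors $\mathbf e=(\mathbf e_1,n\mathbf t)$, with $n=n_s$ or $n_f$, have $\mathbf e_1n\ne0$, and
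\begin{equation}\label{ns}
n_s^2c_s^2+n_f^2c_f^2=c_A^2 .
\end{equation}
These four fields are GN, since
\[
W'''(\mathbf e,\mathbf e,\mathbf e)=-\mathbf e_1\big[\mathbf e_1^2\,\p_v^2p|_S+3v^{-2}(\bb_0n-|\bb|\mathbf e_1)^2\big]\ne0 .
\]
Thus (H1) holds. In the frame of the discontinuity, the mode of speed $+c_f$ moves to the right, and the other five transversal modes move to the left.

\emph{Condition (F).} Let $\rho(\xi)$ increase from $0$ to $\vartheta<\pi$, with $\rho'=O(e^{-c\xi^2})$, and let $w$ be as in (F). Since $S$ is constant on $\cM$, the entropy component of $w$ is freely transported, and so it vanishes. The speeds are constant on $\cM$, and the remaining components $F_k=\lambda_kw_k$ satisfy
\[
\lambda_j^{-1}F_{j,t}+F_{j,\xi}+\rho'\sum_k(l_j\p_\rho r_k)F_k=0 .
\]
Let $A$ denote the Alfv\'en mode of speed $-c_A$. The only nonzero couplings are between $A$ and the modes of speed $s\in\{\pm c_s,\pm c_f\}$:
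\[
l_A\p_\rho r_s=\frac n2\Big(1-\frac s{c_A}\Big),\qquad l_s\p_\rho r_A=-\frac n2\Big(1-\frac{c_A}s\Big).
\]
Their product is $n^2(c_A-s)^2/(4c_As)$. After multiplying the $F_s$ by constants, the coupling is thus skew-symmetric for $s<0$ and symmetric for $s>0$.

Group the modes as $\mathbf F_1=(F_A,F_{-c_s},F_{-c_f})$, $\mathbf F_2=F_{c_s}$ and $\mathbf F_3=F_{c_f}$. Let $I_i$ be the sum of $F_k^2/|\lambda_k|$ over the $i$-th group. Put $y=\vartheta-\rho$ and $(\varsigma_1,\varsigma_2,\varsigma_3)=(1,1,-1)$. The skew couplings cancel, and we get
\[
\p_tI_i+\rho'\varsigma_i\p_y|\mathbf F_i|^2\le2\rho'\sum_jg_{ij}|\mathbf F_i||\mathbf F_j| .
\]
The matrix $g$ is symmetric, and its only nonzero entries on or above the diagonal are $g_{12},g_{13}>0$. By \eqref{ns} and $c_s\ge c_A/10$,
\[
g_{12}^2\le\frac{(c_A-c_s)^2}{4c_Ac_s}\le\frac{81}{40}<\frac94,\qquad
g_{13}^2\le\frac{c_A(c_f-c_A)^2}{4c_f^3}\le\frac1{27}<\frac1{25}.
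\]
With $\bar y=\frac32(y+0.008)$, define
\[
\alpha_1=\tfrac2{15}\sinh\bar y,\qquad\alpha_2=\tfrac2{15}(\cosh\bar y-1),\qquad\alpha_3=1-\tfrac4{225}(\cosh\bar y-1).
\]
These functions are positive for $0\le y\le\pi$, because $\cosh4.725<57$. Their $y$-derivatives satisfy $\alpha_1'=\frac32\alpha_2+\frac15$, $\alpha_2'=\frac32\alpha_1$ and $-\alpha_3'=\frac15\alpha_1$. Hence, with $\alpha_i^*(y)=\alpha_i(\vartheta-y)$,
\[
\varsigma_i\alpha_i'>\sum_jg_{ij}\alpha_j,\qquad-\varsigma_i\alpha_i^{*\prime}>\sum_jg_{ij}\alpha_j^*\qquad\text{on }[0,\vartheta].
\]
Give the $i$-th group the weight $\alpha_i^*/\alpha_i$, and write $|\mathbf F_i|=\alpha_i\omega_i$. Then the sum in Lemma \ref{lem:F} is at most
\[
\rho'\sum_i\varsigma_i(\alpha_i^{*\prime}\alpha_i-\alpha_i^*\alpha_i')\,\omega_i^2
+\rho'\sum_{i,j}\alpha_i^*g_{ij}\alpha_j(\omega_i^2+\omega_j^2)\le-c\rho'|w|^2 .
\]
So (F) holds, and with it (L), for every such function $\rho$.

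\emph{The profile.} Define a linear function of the conserved variables by
\[
\Pi u=\frac1{2|\bb_-|}\Big(\frac{v\bb}{v_-}-\frac{\sw}{\sqrt{v_-}}\Big)\in\R^2 .
\]
On $\cM$ we have $u=\text{const}+\iota\mathbf t$, where $\iota$ is linear and $\Pi\iota=I$. Moreover $\Pi u=\mathbf t$, $r_0=\iota\mathbf n$, $l_0=\mathbf n\cdot\Pi$, and $\nu_0$ is the constant $\nu=\frac12(\mu_2/v+\mu_3/v^2)$. In terms of the plane curve $\mathbf x=\Pi X$, problem \eqref{red} reads
\begin{equation}\label{csf}
\mathbf x_x=\mathbf t,\qquad\mathbf x_t\cdot\mathbf n=\nu\rho_x .
\end{equation}
This is the curve shortening flow in an arc length parametrization.

A viscous contact wave gives a self-similar expanding solution $\mathbf x=\sqrt t\,\mathbf c(\xi)$, with $\mathbf c=\xi\mathbf t-2\Pi J$. Such curves are classical, see \cite{Ha}, and we recall the computation. The curve satisfies $\mathbf c'=\mathbf t$ and $\mathsf N:=\mathbf c\cdot\mathbf n=2\nu\rho'$. With $\mathsf T=\mathbf c\cdot\mathbf t$,
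\[
\mathsf N'=-\mathsf N\mathsf T/2\nu,\qquad\mathsf T'=1+\mathsf N^2/2\nu .
\]
So $\mathsf N$ has a fixed sign and Gaussian decay, and $\mathsf T^2+\mathsf N^2+4\nu\log|\mathsf N|$ is constant. If $\mathsf N_0=\max|\mathsf N|$, the total rotation is
\[
2\int_0^1\big(1-s^2-4\nu\mathsf N_0^{-2}\log s\big)^{-1/2}ds .
\]
As $\mathsf N_0$ runs through $(0,\infty)$, this takes exactly the values in $(0,\pi)$. In particular, there is no viscous contact wave for $\vartheta=\pi$.

For $\vartheta<\pi$, take the curve on which $\rho$ increases from $0$ to $\vartheta$, and translate its parameter by $\xi_0\in\R$. For any $K\in\ker\Pi$, the flux
\[
J=\tfrac12\iota(\xi\mathbf t-\mathbf c)+K
\]
satisfies the first two equations of \eqref{prof}, and $l_0J\to0$ at both ends. It remains to make the six incoming components of $J(\pm\infty)$ vanish. This is an affine system for the six unknowns $(\xi_0,K)$. A solution of the homogeneous system gives a function $\frac12\xi_0\iota\mathbf t+K$ that satisfies the hypotheses of (L), so $\xi_0=0$ and $K=0$. The system is therefore solvable, and the viscous contact wave exists.

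\emph{Condition (S).} Write $\Pi\Phi=\varphi\,\mathbf t+\Psi\mathbf n$, so that $\Psi=l_0\Phi$, and let $\mathsf q=\mathbf x_t\cdot\mathbf t=O(t^{-1/2})$. By \eqref{csf}, $\rho_t=\nu\rho_{xx}+\mathsf q\rho_x$. The linearization of \eqref{csf} is
\[
\varphi_x=\rho_x\Psi,\qquad\Psi_t+\rho_t\varphi=(\nu\p_x+\mathsf q)(\Psi_x+\rho_x\varphi).
\]
The terms containing $\varphi$ cancel, and we are left with
\[
\Psi_t=\nu\Psi_{xx}+\mathsf q\Psi_x+\nu\rho_x^2\Psi .
\]
Translations of the plane are symmetries of \eqref{csf}, so $\Psi_0=\cos(\rho-\vartheta/2)$ solves the same equation. Since $\vartheta<\pi$, we have $\Psi_0\ge\cos(\vartheta/2)>0$. Applying \eqref{mp} to $\Psi/\Psi_0$ gives $\Psi=0$.

\emph{The rate.} Since
\[
\theta\,dS=dE+(p+\tfrac12|\bb|^2)\,dv-\su\,d\su-\sw\cdot d\sw-\bb\cdot d(v\bb),
\]
the derivative of this covector along the profile is $-2v|\bb|^2\rho'\,l_0$. Also $dS\cdot J'=\frac\xi2\,dS\cdot U'=0$ and $l_0J=-\nu\rho'$. Hence
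\[
\theta\,(dS\cdot J)'=2\nu v|\bb|^2\rho'^2>0 .
\]
At $+\infty$ the flux $J$ belongs to the fast mode, so $dS\cdot J(+\infty)=0$. It follows that $dS\cdot J(-\infty)\ne0$. Thus the radiation coefficient of the entropy field, which is LD, does not vanish. By \eqref{rate}, the decay rate is exactly $t^{-1/4}$. \qed

\end{document}
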